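\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}
\newcommand{\CT}{\mathcal T}
\newcommand{\CO}{\mathcal O}
\newcommand{\ol}{\overline}
\newcommand{\sur}{\twoheadrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\hh}{ht}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\E}{E}
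\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tor}{tor}

\title[Optimal stability theorems for positively graded rings]{Optimal stability theorems for positively graded rings and the Hermite ring conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R=\bigoplus_{i\ge0}R_i$ be a commutative Noetherian graded ring of dimension $d\ge2$ such that $R_0$ and the closed fibres of $R$ over $R_0$ have dimension less than $d$. We prove that, over any localization of $R$, every projective module of rank $d$ has a unimodular element and is cancellative. No condition on its determinant or its Quillen ideal is needed, and the rank cannot be lowered. For arbitrary graded rings we give a splitting criterion which answers a question of Lindel in full. When $R_0$ is a field of characteristic $p$, we prove cancellation in rank $d$ if $p=0$ or $p>d$, and we give counterexamples for all remaining pairs $(p,d)$. As a consequence, the Hermite ring conjecture is false.
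\end{abstract}

\maketitle

\section{Introduction}

By classical theorems of Serre and Bass, a projective module over a Noetherian ring of dimension $d$ has a unimodular element and is cancellative once its rank exceeds $d$. Eisenbud and Evans conjectured, and Plumstead \cite{P} proved, that rank $d$ suffices for a polynomial ring $R_0[T]$ of dimension $d$. In 1987 Lindel \cite{Li87} took up the splitting problem for a graded ring $R=\bigoplus_{i\ge0}R_i$ of dimension $d\ge2$. Let $P$ be a projective $R$-module of rank $d$, and let $J(R_0,P)$ be its Quillen ideal, consisting of those $s\in R_0$ for which $P_s$ is extended from $(R_0)_s$. Lindel \cite[Theorem 2.5]{Li87} found a unimodular element in $P$ under three hypotheses:
\begin{enumerate}
\item[(L1)] $\dim(R_0)=d-1$;
\item[(L2)] $R$ has $n$ homogeneous generators over $R_0$ whose ideal of relations has height at least $n-1$;
\item[(L3)] $P_{1+J(R_0,P)R_+}$ has a unimodular element.
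\end{enumerate}
He asked whether (L2) is needed \cite[Remark 2.6]{Li87}. For domains, Banerjee obtained the following.

\begin{theorem}[{\cite[Theorems 1.2--1.4]{Ba}}]\label{ban}
Let $R$ be a non-trivially graded Noetherian domain of dimension $d\ge2$ with $\dim(R_0)\ge1$, and let $P$ be a projective $R$-module of rank $d$.
\begin{enumerate}
\item If $I$ is an ideal of height $d$, then any $d$ generators of $I/I^2$ lift to generators of $I$. If $\det(P)$ is trivial, then $P$ has a unimodular element.
\item Every unimodular row of length $d+1$ is the first row of an invertible matrix homotopic to the identity. If $J(R_0,P)\ne0$, then $P$ is cancellative.
\end{enumerate}
\end{theorem}

For $d\ge3$, part (1) is also proved in \cite{Ba} for localizations of $R$ and for certain monoid rings. More recently, Garg and Gupta \cite{GG} treated the graded subalgebras of $R_0[T,T^{-1}]$, Noetherian or not. In rank greater than $\dim(R_0)$ they proved cancellation, and they proved splitting when the determinant is extended from $R_0$.

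We call a graded ring $R$ of dimension $d$ \emph{non-degenerate} if
\[
\dim(R_0)<d\quad\text{and}\quad\dim(R/\m R)<d\ \text{ for every maximal ideal }\m\subset R_0 .
\]
The non-degenerate domains are exactly the rings in Theorem \ref{ban}. Our first result removes all the conditions on $P$, as well as the assumption that $R$ is a domain. It is proved in Theorems \ref{lift}, \ref{can} and \ref{gen}.

\begin{theorem}\label{A}
Let $R$ be a non-degenerate Noetherian graded ring of dimension $d\ge2$. Let $A$ be any localization of $R$, and let $P$ be a projective $A$-module of rank $d$.
\begin{enumerate}
\item If $I\subset A$ is an ideal with $\dim(A/I)\le d-2$, then every surjection $P\sur I/I^2$ lifts to a surjection $P\sur I$. Taking $I=A$, we see that $P$ has a unimodular element.
\item The elementary group $\E(A\oplus P)$ acts transitively on $\Um(A\oplus P)$. In particular, $P$ is cancellative.
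\item If $\dim(A)=d$, then every finitely generated $A$-module $M\neq0$ satisfies the Eisenbud--Evans bound
\[
\mu(M)\le\max\{\mu(M_\p)+\dim(A/\p):\ \p\in\Supp(M),\ \dim(A/\p)<d\}.
\]
\end{enumerate}
\end{theorem}

The monoid rings of \cite{Ba} are covered by this theorem (Corollary \ref{monoid}). Part (2) with $P$ free settles the question raised in \cite[Remark 3.7]{Ba}. For an arbitrary graded ring, the quotients appearing in the definition of non-degeneracy carry the whole obstruction to splitting.

\begin{theorem}\label{B}
Let $R$ be any Noetherian graded ring of dimension $d\ge2$. A projective $R$-module $P$ of rank $d$ has a unimodular element if and only if $P/R_+P$ has one and $P/\m P$ has one for every maximal ideal $\m\subset R_0$. In particular, {\rm(L2)} can be dropped from Lindel's theorem.
\end{theorem}

Among non-trivially graded domains, this leaves the case where $R_0$ is a field. Splitting can then fail \cite[Example 4.6]{Ba}. On the other hand, stably free modules of rank $d$ are free if $d!$ is invertible, by a theorem of Rao \cite{Rao}; see \cite[Remark 3.8]{Ba}. We extend this to all projective modules and show that the condition on $d!$ is exactly the right one.

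\begin{theorem}\label{C}
Let $d\ge2$ and let $F$ be a field.
\begin{enumerate}
\item If $d!\ne0$ in $F$, then every projective module of rank $d$ over a $d$-dimensional Noetherian graded ring with $R_0=F$ is cancellative.
\item Suppose that $d!=0$ in $F$. Let $K=F(a_0,\dots,a_d)$ be a rational function field, and let $s_0,s_1,\ldots$ be Sylvester's sequence $2,3,7,43,\ldots$. Then the unimodular row $(x_0-a_0,\dots,x_d-a_d)$ is not completable over the $d$-dimensional graded factorial domain
\[
K[x_0,\dots,x_d]/\langle x_0^{s_0}+\dots+x_d^{s_d}\rangle .
\]
\end{enumerate}
\end{theorem}

The proof is contained in Theorems \ref{can} and \ref{ex}. For $d=2$, the ring in (2) is the characteristic two version of Bloch's surface $x^2+y^3+z^7=0$. The same construction shows that the rank in Theorem \ref{A} is optimal for every possible value of $\dim(R_0)$ (Theorem \ref{opt}).

\subsection{On the Hermite ring conjecture}
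A ring is \emph{Hermite} if all finitely generated stably free modules over it are free. Local rings are Hermite. The Hermite ring conjecture \cite[Chapter V, \S3]{Lam} predicts that $B[T]$ is Hermite whenever $B$ is. Yengui \cite{Y} proved it for $\dim(B)\le1$. Rao \cite{Rao} proved that unimodular rows of length $d+1$ over $B[T]$ are completable if $B$ is Noetherian local of dimension $d$ and $d!$ is invertible. To our knowledge the conjecture has remained open. We show that it fails in dimension two.

\begin{theorem}\label{D}
Let $B$ be the local ring at the origin of the surface $x^2+y^3+z^7=0$ over $\mathbb F_2(a,b,c)$. Then the unimodular row
\[
(xT^{21}-a,\ yT^{14}-b,\ zT^{6}-c)
\]
is not completable over $B[T]$. More generally, for every prime $p\le d$ there is a Noetherian local factorial domain $B$ of dimension $d$ and characteristic $p$ such that $B[T]$ has a non-free stably free module of rank $d$.
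\end{theorem}

\subsection{Layout of the article}
Section \ref{pre} collects some standard tools, and Section \ref{ur} treats unimodular rows. The lifting theorem is proved in Section \ref{main} and the cancellation theorem in Section \ref{cs}. Section \ref{field} constructs the counterexamples and can be read independently of Sections \ref{ur}--\ref{cs}. Section \ref{app} contains the applications, including Theorems \ref{B} and \ref{D}. Theorem \ref{ban} is not used in the proofs.

\subsection{Convention}
Rings are commutative and Noetherian, modules are finitely generated, and projective modules have constant rank. The zero ring has dimension $-1$. The letter $R$ always denotes an $\mathbb N$-graded ring of dimension $d\ge2$, with $R_+=\bigoplus_{i\ge1}R_i$, and $A$ denotes its localization at an arbitrary multiplicative set. We write $\mu(-)$ for the minimal number of generators, $e_i$ for the standard basis vectors, and $\langle v\rangle$ for the ideal generated by the entries of a row $v$.

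\section{Preliminaries}\label{pre}

In this section we fix our terminology and record four lemmas.

\begin{definition}
Let $B$ be a ring and $\fa\subset B$ an ideal.
\begin{enumerate}
\item A \emph{zero} of an element $m$ of a $B$-module $M$ is a prime $\p$ with $m\in\p M_\p$. An element of a projective module $P$ is \emph{unimodular} if it has no zeros. These elements form the set $\Um(P)$, and $\Um_n(B)=\Um(B^n)$. A row is \emph{completable} if it is the first row of an invertible matrix.
\item $\Um_n(B,\fa)$ consists of the unimodular rows congruent to $e_1$ modulo $\fa$, and $\GL_n(B,\fa)$ of the invertible matrices congruent to the identity. The group $\E_n(B,\fa)$ is the normal subgroup of $\E_n(B)$ generated by the elementary matrices $E_{ij}(\lambda)$ with $\lambda\in\fa$.
\item $\E(B\oplus P)$ is the group generated by the automorphisms $(a,p)\mapsto(a,p+ap')$ and $(a,p)\mapsto(a+\varphi(p),p)$, where $p'\in P$ and $\varphi\in P^*$.
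\item A prime $\p\subset R$ is a \emph{top prime} if $\dim(R/\p)=d$. Top primes are minimal, hence homogeneous. A top prime is \emph{degenerate} if it contains $R_+$ or a maximal ideal of $R_0$. Thus $R$ is non-degenerate if and only if it has no degenerate primes.
\end{enumerate}
\end{definition}

The first lemma is the general position theorem of Eisenbud and Evans \cite{EE}.

\begin{lemma}\label{gp}
Let $P$ be a projective $B$-module of rank $n$, let $p\in P$, and let $\fa\subset B$ be an ideal. Then there is $p'\in p+\fa P$ all of whose zeros outside $V(\fa)$ have height at least $n$.
\end{lemma}

\begin{proof}
For a principal ideal this is \cite[Corollary 2.13]{BS}. Apply that case to the generators $a_1,\dots,a_r$ of $\fa$ in turn, noting that the $i$-th step does not change the zeros in $V(a_i)$.
\end{proof}

If $p$ is unimodular, then $(a,p)$ lies in the $\E(B\oplus P)$-orbit of $(1,0)$. So the lemma contains Bass's theorem that $\E(B\oplus P)$ is transitive on $\Um(B\oplus P)$ when $n>\dim(B)$.

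\begin{lemma}\label{height}
If $\q\subset R$ is a prime of height $d$, then $\q\cap R_0$ is a maximal ideal of $R_0$.
\end{lemma}

\begin{proof}
Consider the prime $\mathfrak n=(\q\cap R_0)\oplus R_+$. If $R_+\subset\q$, then $\mathfrak n=\q$. Otherwise $\mathfrak n$ strictly contains the prime $\q^*$ generated by the homogeneous elements of $\q$, and $\hh(\q^*)\ge d-1$ by \cite[Theorem 1.5.8]{BH}. In both cases $\hh(\mathfrak n)=d$, so $\mathfrak n$ is maximal.
\end{proof}

\begin{lemma}\label{hom}
Let $\CT$ be a set of top primes, none of which contains $R_+$. Let $\Omega$ consist of $1$ and the homogeneous elements of $R_+$ lying in no member of $\CT$. Let $\fc$ be a homogeneous ideal contained in no member of $\CT$.
\begin{enumerate}
\item $(\Omega^{-1}R)_{\rm red}$ is a finite product of principal ideal domains.
\item For every projective $A$-module $P$ there is $g\in\Omega\cap\fc\cap R_+$ such that $P_g$ is free.
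\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneous prime avoidance \cite[Lemma 1.5.10]{BH}, the set $\Omega$ meets $\fc\cap R_+$ for every such $\fc$. Hence the members of $\CT$ give the only homogeneous primes of $\Omega^{-1}R$. Minimal primes over homogeneous ideals are homogeneous. So these primes are pairwise comaximal, and modulo each of them every non-zero homogeneous element is a unit. Such a quotient is a field or a Laurent polynomial ring in one variable over a field \cite[Lemma 1.5.7]{BH}. This proves (1). It follows that $\Omega^{-1}P$ is free modulo nilpotents, hence free, and this gives (2).
\end{proof}

We also need the \emph{double} $B\times_{B/\fa}B$ of a ring $B$ along $\fa$. It is a finite extension of the diagonal copy of $B$.

\begin{lemma}\label{double}
Let $v\in\Um_n(B,\fa)$. If the row $(v,e_1)$ is completable over the double, then $v\in e_1\GL_n(B,\fa)$. If it has an elementary completion, then $v\in e_1\E_n(B,\fa)$.
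\end{lemma}

\begin{proof}
Let $(\sigma_1,\sigma_2)$ be a completion. Then $\sigma_2^{-1}\sigma_1\in\GL_n(B,\fa)$ has first row $v$. If $(\sigma_1,\sigma_2)$ is a product of elementary matrices, then $\sigma_1$ and $\sigma_2$ have the same image in $\E_n(B)/\E_n(B,\fa)$.
\end{proof}

\section{Unimodular rows}\label{ur}

Here we deal with rows of length $d+1$. We start with a semilocal statement, which rests on the two-step argument behind Plumstead's generalized dimension functions \cite{P}.

\begin{lemma}\label{semi}
Let $\fa\subset R_0$ be an ideal with $R_0/\fa$ Artinian, and put $B=(1+\fa)^{-1}R$. Let $\fe\subset R$ be an ideal contained in every degenerate prime. Then for each $v\in B^d$ there is $v'\in v+\fe B^d$ with no zeros outside $V(\fe)$.
\end{lemma}

\begin{proof}
A top prime containing $\fa$ is degenerate. So we can choose $s\in\fa$ outside all non-degenerate top primes.

Apply Lemma \ref{gp} over $B/sB$ to the ideal $\fe$. A remaining zero in $V(s)\setminus V(\fe)$ has height $d$ in $B/sB$, so it contains a top prime containing $s$. That top prime is degenerate and therefore contains $\fe$, a contradiction. Thus we may assume that $v$ has no zeros in $V(s)\setminus V(\fe)$.

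Now apply Lemma \ref{gp} over $B$ to the ideal $s\fe$. A remaining zero outside $V(s\fe)$ has height $d$. By Lemma \ref{height} it contains a maximal ideal of $R_0$ disjoint from $1+\fa$. This maximal ideal contains $\fa$, and hence $s$, which is again a contradiction.
\end{proof}

We use two known results on rows.
\begin{itemize}
\item \emph{The graded local-global principle} \cite[Corollary 7.4]{Gu}. Let $v\in\Um_n(R,R_+)$ with $n\ge3$. If $v\in e_1\E_n(R\otimes_{R_0}(R_0)_\m)$ for all maximal ideals $\m\subset R_0$, then $v\in e_1\E_n(R)$.
\item \emph{Rao's theorem} \cite[Corollary 2.5]{Rao}. If $\dim(B)=d$ and $d!$ is a unit in $B$, then every $v(T)\in\Um_{d+1}(B[T])$ lies in $v(0)\GL_{d+1}(B[T])$.
\end{itemize}

\begin{theorem}\label{rows}
\leavevmode
\begin{enumerate}
\item If $R$ is non-degenerate, then $\Um_{d+1}(A)=e_1\E_{d+1}(A)$.
\item If $\dim(R_0)<d$ and $d!$ is a unit in $R$, then $\Um_{d+1}(A)=e_1\GL_{d+1}(A)$.
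\end{enumerate}
\end{theorem}

\begin{proof}
We first reduce to $A=R$; compare \cite[Corollary 3.9]{Ba}. A unimodular row over $A$ comes from some $v\in\Um_{d+1}(R_s)$, with $s$ a unit in $A$. Since $s$ lies in the Jacobson radical of $R_{1+sR}$, we have $\dim((R_{1+sR})_s)<d$. By Bass's theorem, $v\varepsilon=e_1$ for some $t\in1+sR$ and $\varepsilon\in\E_{d+1}(R_{st})$. As $s$ and $t$ are comaximal and $d+1\ge3$, we can write $\varepsilon=\varepsilon_1\varepsilon_2$ with $\varepsilon_1\in\E_{d+1}(R_s)$ and $\varepsilon_2\in\E_{d+1}(R_t)$ \cite[\S3]{Su77}. Then $v\varepsilon_1$ and $e_1\varepsilon_2^{-1}$ patch to a unimodular row over $R$.

So let $v\in\Um_{d+1}(R)$. Since $\dim(R_0)<d$, we may assume that $v\equiv e_1$ modulo $R_+$.

For (1) we argue as in \cite[Lemma 3.1]{GG}. Write $v=(a,x)$, and let $\m\subset R_0$ be maximal. Lemma \ref{semi}, with $\fa=\m$ and $\fe=aR$, shows that some $x+a\lambda$ is unimodular over $(1+\m)^{-1}R=R\otimes_{R_0}(R_0)_\m$. So $v$ has an elementary completion over this ring, and the local-global principle applies.

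For (2), let $v(T)$ be the image of $v$ under the Swan--Weibel homomorphism $R\to R[T]$, $\sum r_i\mapsto\sum r_iT^i$. Then $v(0)=e_1$ and $v(1)=v$, so Rao's theorem applies.
\end{proof}

\section{Main theorems}\label{main}

The lifting theorem is proved in two stages. We first lift generators of zero-dimensional ideals, keeping control modulo a homogeneous element $g$. This control then allows us to remove the zeros of an element of any module which becomes free on inverting $g$.

\emph{In the next two propositions, $g\in R_+$ is a homogeneous element lying in every degenerate prime.} The first proof rescales the grading by an element of $R_0$, a device due to Lindel \cite{Li87,Li95}.

\begin{proposition}\label{zero}
Let $J\subset R$ be an ideal of height $d$ with $J+gR=R$. Let $f\in R^d$ satisfy $J=\langle f\rangle+J^2$. Then there is $\beta\in R^d$ such that
\[
\langle\beta\rangle=J,\qquad\beta\equiv f\pmod{J^2},\qquad\beta\equiv e_d\pmod g .
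\]
\end{proposition}

\begin{proof}
By the Chinese remainder theorem we may assume that $f\equiv e_d$ modulo $g$. Put $\fa=J^2\cap R_0$ and $B=(1+\fa)^{-1}R$. By Lemma \ref{height}, the ring $R_0/\fa$ is Artinian. Lemma \ref{semi} gives $\gamma\in f+gJ^2B^d$ with no zeros outside $V(gJ)$. It has none in $V(g)$ either, so $\langle\gamma\rangle=JB$ by Nakayama's lemma.

Choose $t\in1+\fa$ such that $\gamma\in f+t^{-1}gJ^2R^d$ and $\gamma$ generates $J_t$. As $g$ is homogeneous and lies in $R_+$, we can write $\gamma=e_d+t^{-1}\sum_{i\ge1}u_i$, where $u_i\in gR^d$ has entries of degree $i$. Define
\[
\beta=e_d+\sum_{i\ge1}t^{2i-1}u_i\in R^d .
\]
Then $\beta\equiv e_d$ modulo $tg$. Over $R_t$ we have $\beta=\chi(\gamma)$, where $\chi$ is the ring automorphism of $R_t$ which multiplies elements of degree $i$ by $t^{2i}$. Since $t\equiv1$ modulo $J^2$, we have $\chi^{\pm1}(r)\equiv r$ modulo $J_t^2$ for all $r\in R_t$. Hence $\chi(J_t)=J_t$, the row $\beta$ generates $J_t$, and $\beta=f$ over $R_t/J_t^2=R/J^2$. At a prime containing $t$, both $\langle\beta\rangle$ and $J$ localize to the unit ideal. Therefore $\langle\beta\rangle=J$.
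\end{proof}

The next proposition is the central step. Its proof includes an explicit relative form of the subtraction principle of Bhatwadekar and Sridharan \cite[Theorem 3.3]{BS}.

\begin{proposition}\label{remove}
Let $\fb\subset A$ be an ideal with $\dim(A/\fb)\le d-2$, and let $M$ be an $A$-module with $M_g\cong A_g^d$. Then for each $m\in M$ there is $m'\in m+g\fb M$ with no zeros in $U=\Spec(A)\setminus V(g\fb)$.
\end{proposition}

\begin{proof}
Choose $\iota:A^d\to M$ which becomes bijective on inverting $g$, and write $g^nm=\iota(v)$. If $u\in\fb A^d$ and $v+g^{n+1}u$ has no zeros in $U$, then neither has $m+g\iota(u)$. Replacing $g$ by $g^{n+1}$, we may therefore assume that $M=A^d$ and $m=v$.

\smallskip\noindent\textbf{Step 1.}
By Lemma \ref{gp} we may assume that all zeros of $v$ in $U$ have height $d$. They are then maximal ideals, minimal over $\langle v\rangle$, so they form a finite set $Z$. Assume $Z\neq\emptyset$, and let $J$ be the intersection of the corresponding primary components of $\langle v\rangle$. Then $J=\langle v\rangle+J^2$.

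The contraction $J'$ of $J$ to $R$ has height $d$, so the primes containing it are maximal. Hence $J'+gR=R$ and $R/J'^2=A/J^2$. Proposition \ref{zero} gives a row $\beta=(a,q)\in A^d$, with $q=(q_2,\dots,q_d)$, such that $\langle\beta\rangle=J$, $\beta\equiv v$ modulo $J^2$, and $q$ has no zeros in $V(g)$.

\smallskip\noindent\textbf{Step 2.}
We arrange that $V(\langle q\rangle)\subset U$ and $\dim(A/\langle q\rangle)\le1$. We may add an element of $aA^{d-1}$ to $q$, since this is a change of basis of $A^d$ which we can apply to $v$ as well.

The zeros of $q$ in $V(ag)$ are the points of $Z$, and none of these lies in $V(\fb)$. As $\dim(A/\fb)<d-1$, Lemma \ref{gp}, applied over $A/\fb$ to the ideal $\langle ag\rangle$, removes all zeros of $q$ in $V(\fb)$. A second application, over $A$ and to the ideal $ag\fb$, ensures that all zeros of $q$ have height at least $d-1$.

\smallskip\noindent\textbf{Step 3.}
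Put $\ol A=A/\langle q\rangle$. We construct a $d\times d$ matrix $\sigma$ over $A$ which is invertible over $\ol A$ and satisfies $v=\beta\sigma$.

Since $v\equiv\beta$ modulo $J^2$, we have $v=\beta\theta$ for a matrix $\theta$ congruent to the identity modulo $J$. Let $\theta_1,\dots,\theta_d$ be its rows. Over $\ol A$ we have $J\ol A=a\ol A$ and $\ol v=a\ol\theta_1$. Thus $\ol\theta_1\equiv e_1$ modulo $a$. A prime of $\ol A$ not containing $a$ lies in $U\setminus Z$, so it is not a zero of $v$, nor of $\theta_1$. Hence $\ol\theta_1\in\Um_d(\ol A,a\ol A)$.

The double of $\ol A$ along $a\ol A$ has dimension at most one, so all unimodular rows over it are completable. By Lemma \ref{double}, $\ol\theta_1$ is the first row of a matrix in $\GL_d(\ol A,a\ol A)$. Its other rows have the form $\ol\theta_i+a\ol\nu_i$ with $\nu_i\in A^d$. The matrix with rows
\[
\sigma_1=\theta_1-\sum_{i\ge2}q_i\nu_i,\qquad\sigma_i=\theta_i+a\nu_i\quad(i\ge2)
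\]
lifts this completion and satisfies $\beta\sigma=\beta\theta=v$.

\smallskip\noindent\textbf{Step 4.}
The ideals $\det(\sigma)g\fb$ and $\langle q\rangle$ are comaximal. Choose $t\in\det(\sigma)g\fb$ with $t\equiv1$ modulo $\langle q\rangle$, and put
\[
v'=v+(1-a)t\,\sigma_1=\bigl(a+(1-a)t,\ q\bigr)\,\sigma .
\]
The row $(a+(1-a)t,q)$ is unimodular and $\sigma$ is invertible over $A_t$. So every zero of $v'$ contains $t$, and is therefore a zero of $v$. The zeros of $v$ in $U$ contain $\langle q\rangle$, so they do not contain $t$. Hence $v'$ has no zeros in $U$.
\end{proof}

We can now prove the lifting theorem for an arbitrary graded ring. If $R$ is non-degenerate we may take $\fc=R$, which gives Theorem \ref{A}(1).

\begin{theorem}\label{lift}
Let $\fc\subset R$ be a homogeneous ideal contained in every degenerate prime. Let $P$ be a projective $A$-module of rank $d$, and let $I\subset A$ be an ideal with $\dim(A/I)\le d-2$. Then every surjection $P\sur I/\fc I^2$ lifts to a surjection $P\sur I$.
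\end{theorem}

\begin{proof}
Lift the given map to $\alpha:P\to I$, and view $\alpha$ as an element of $P^*$. Since $\alpha(P)+\fc I^2=I$, it has no zeros in $V(\fc)\setminus V(I)$. By Nakayama's lemma, it suffices to find $\alpha'\in\alpha+\fc I^2P^*$ with no zeros outside $V(I)$.

Let $\CT$ be the set of top primes not containing $\fc$. None of them is degenerate. Lemma \ref{hom} gives a homogeneous $g\in\fc\cap R_+$, lying in no member of $\CT$, such that $P_g$ is free. Apply Lemma \ref{gp} over $A/gA$ to the ideal $\fc I^2$. A remaining zero in $V(g)\setminus V(\fc I)$ has height $d$ in $A/gA$. It then contains a top prime containing $g$, and hence contains $\fc$, which is absurd. So we may assume that $\alpha$ has no zeros in $V(g)\setminus V(I)$. Now Proposition \ref{remove}, with $M=P^*$ and $\fb=I^2$, provides $\alpha'$.
\end{proof}

\begin{example}
The bound on $\dim(A/I)$ cannot be relaxed. Let $R=R_0[T]$, where $R_0=\mathbb R[x_1,\dots,x_d]/\langle\sum x_i^2-1\rangle$, and let $I=\langle T^2-T\rangle$. The row $(T^2-T)((1-T)e_1+Tx)$ generates $I/I^2$. A lift generating $I$ would be $(T^2-T)u(T)$, with $u(T)$ unimodular, $u(0)=e_1$ and $u(1)=x$. The identity map of the sphere $S^{d-1}$ would then be null-homotopic.
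\end{example}

\section{Cancellation of projective modules}\label{cs}

We now pass from rows to projective modules. The method is that of Lindel \cite{Li95}. The idea of applying it to a homogeneous element of positive degree is due to Garg and Gupta \cite[\S4]{GG}.

\begin{theorem}\label{can}
Let $P$ be a projective $A$-module of rank $d$.
\begin{enumerate}
\item If $R$ is non-degenerate, then $\E(A\oplus P)$ is transitive on $\Um(A\oplus P)$.
\item If $\dim(R_0)<d$ and $d!$ is a unit in $R$, then $\Aut(A\oplus P)$ is transitive on $\Um(A\oplus P)$.
\end{enumerate}
In both cases $P$ is cancellative.
\end{theorem}

\begin{proof}
Apply Lemma \ref{hom} to the set of all top primes. We get a homogeneous $g\in R_+$ such that $P_g$ is free and $\dim(A/gA)<d$. After replacing $g$ by a power, there are maps $\iota:A^d\to P$ and $\pi:P\to A^d$ such that $\pi\iota$ and $\iota\pi$ are both multiplication by $g$. Put
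\[
\tilde\iota=1\oplus\iota:A^{d+1}\to A\oplus P,\qquad\tilde\pi=g\oplus\pi:A\oplus P\to A^{d+1}.
\]

Let $(a,p)\in\Um(A\oplus P)$. By Bass's theorem over $A/g^2A$, we may assume that $(a,p)\equiv(1,0)$ modulo $g^2$. Then $p=\iota(x)$ with $x\in gA^d$. The row $v=(a,x)$ lies in $\Um_{d+1}(A,gA)$, and $\tilde\iota(v)=(a,p)$.

The double of $A$ along $gA$ is a localization of $R\times_{R/gR}R$. This graded ring is a finite extension of $R$ with degree zero part $R_0$, so it satisfies the same hypothesis as $R$. By Theorem \ref{rows} and Lemma \ref{double}, we have $v\in e_1\E_{d+1}(A,gA)$ in case (1), and $v\in e_1\GL_{d+1}(A,gA)$ in case (2).

\smallskip\noindent\textbf{Case 1.}
By \cite[Lemma 2.2]{vdK}, the group $\E_{d+1}(A,gA)$ lies in the group generated by the matrices $E_{1i}(\lambda)$ and $E_{i1}(g\lambda)$, $\lambda\in A$. So $e_1$ is carried to $v$ by a sequence of operations
\[
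(b,y)\mapsto(b,y+bu),\qquad(b,y)\mapsto(b+g\varphi(y),y),
\]
with $u\in A^d$ and $\varphi\in(A^d)^*$. The map $\tilde\iota$ intertwines these with the generators of $\E(A\oplus P)$ defined by $\iota(u)\in P$ and $\varphi\pi\in P^*$. Hence $(a,p)$ lies in the orbit of $(1,0)$.

\smallskip\noindent\textbf{Case 2.}
Let $\sigma=1+g\nu$ be an automorphism of $A^{d+1}$ sending $e_1$ to $v$. Since $\tilde\pi\tilde\iota=g$, the endomorphism $\tilde\sigma=1+\tilde\iota\nu\tilde\pi$ of $A\oplus P$ has inverse $1-\tilde\iota\sigma^{-1}\nu\tilde\pi$ and satisfies $\tilde\sigma\tilde\iota=\tilde\iota\sigma$. Thus $\tilde\sigma(1,0)=(a,p)$.

\smallskip
In both cases $A\oplus P\cong A\oplus Q$ implies $P\cong Q$. Further free summands cancel by Bass's theorem.
\end{proof}

\section{Graded algebras over a field}\label{field}

In this section we construct the counterexamples. Fix an integer $s_0\ge2$, and define $N_j=s_0\cdots s_j$ and $s_{j+1}=N_j+1$. For a field $k$ put
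\[
f_j=x_0^{s_0}+\dots+x_j^{s_j},\qquad H_j(k)=k[x_0,\dots,x_j]/\langle f_j\rangle,\qquad\deg x_i=N_j/s_i .
\]
This graded ring has dimension $j$ and degree zero part $k$. If $a\in k^{j+1}$ and $f_j(a)\ne0$, then $x-a=(x_0-a_0,\dots,x_j-a_j)$ is a unimodular row over $H_j(k)$.

Write $w_i=N_j/s_i$ for $i\le j$. There is an isomorphism
\begin{equation}\label{chart}
H_{j+1}(k)_{x_{j+1}}\cong k[x_0,\dots,x_j]_{f_j},\qquad x_i\mapsto(-f_j)^{w_i}x_i,\quad x_{j+1}\mapsto-f_j,
\end{equation}
with inverse $x_i\mapsto x_i/x_{j+1}^{w_i}$. Since $x_{j+1}$ is a non-zero divisor, $H_{j+1}(k)$ is a domain. For $j\ge1$ the element $x_{j+1}$ is therefore prime, so $H_{j+1}(k)$ is factorial by Nagata's criterion.

\begin{theorem}\label{ex}
Let $d\ge1$, let $F$ be a field, and let $K=F(a_0,\dots,a_d)$ be a rational function field.
\begin{enumerate}
\item If $d!=0$ in $F$, then the row $x-a$ is not completable over $H_d(K)$.
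\item If $s_0>(d-1)!$, then some projective $H_d(K)$-module of rank $d$ has no unimodular element.
\end{enumerate}
\end{theorem}

The proof transports the determinant on the Artinian ring $H_0$ up the tower $H_0,H_1,H_2,\ldots$. The result is an invariant of rows over $H_d(K)$ which is divisible by $d!$ on completable rows. The use of exterior powers to produce the factorial goes back to Suslin \cite{Su82}. Detecting a non-completable row by patching a vector bundle is an idea of Mohan Kumar \cite{MK}.

\subsection{Torsion and weights}
For a $k$-algebra $B$ put $\ol K_1(B)=K_1(B)/k^*$. Call a complex of based free $B$-modules \emph{trivial} if it is a direct sum of shifts of $B\xrightarrow{1}B$. Let $C$ be a bounded acyclic complex of based free $B$-modules. After adding a trivial complex to $C$, there is an isomorphism $(\sigma_l):C'\to C$ with $C'$ trivial. The Whitehead torsion
\[
\tor(C)=\sum_l(-1)^l[\sigma_l]\in\ol K_1(B)
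\]
does not depend on the choices \cite[\S\S3--4]{Mi66}. For $v\in\Um_n(B)$, let $\kappa(v)$ be the torsion of the Koszul complex of $v$. If $v$ is the first row of $\sigma\in\GL_n(B)$, then the exterior powers of $\sigma$ map this complex isomorphically onto the Koszul complex of $e_1$, which is trivial. Hence
\begin{equation}\label{kos}
\kappa(v)=-\sum_l(-1)^l[\Lambda^l\sigma].
\end{equation}

Define $L_n\in\mathbb Z[[z]]$ by $L_1=z/(1+z)$ and $L_{n+1}=zL_n'$.

\begin{definition}
Let $V$ be an abelian group. A homomorphism $\phi:\ol K_1(B)\to V$ has \emph{weight} $n$ if, for all $N$ and all $\sigma\in\GL_N(B)$,
\[
\sum_l\phi(\Lambda^l\sigma)z^l=(1+z)^NL_n(z)\,\phi(\sigma)\quad\text{in }V[[z]].
\]
\end{definition}

For example, $\det:\ol K_1(B)\to B^*/k^*$ has weight one, because $\det(\Lambda^l\sigma)=\det(\sigma)^{\binom{N-1}{l-1}}$.

\begin{lemma}\label{fact}
Let $\phi$ have weight $n$. Then for every $\sigma\in\GL_n(B)$,
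\[
\sum_l(-1)^l\phi(\Lambda^l\sigma)=-(n-1)!\,\phi(\sigma).
\]
In particular, $\phi(\kappa(v))\in(n-1)!\,V$ for every completable $v\in\Um_n(B)$.
\end{lemma}

\begin{proof}
Put $p_n=(1+z)^nL_n$. Then $p_1=z$ and $p_{n+1}=z((1+z)p_n'-np_n)$. So $p_n$ is a polynomial with $p_n(-1)=-(n-1)!$. Set $z=-1$ in the definition, and use \eqref{kos} for the last assertion.
\end{proof}

\subsection{Two patching constructions}
Fix $k$ and $j\ge0$. Write $S=k[x_0,\dots,x_j]$, $f=f_j$, $H=H_j(k)$ and $B=H_{j+1}(k)$. For a class $y$ in a Grothendieck ring of vector bundles, put
\[
\lambda_z(y)=\sum_l\lambda^l(y)z^l,\qquad\psi_z(y)=z\lambda_z'(y)/\lambda_z(y),
\]
where the prime means $d/dz$. The operation $\lambda_z$ turns sums into products, so $\psi_z$ is additive.

\smallskip\noindent\textbf{Milnor patching.}
Let $D=S\times_HS$. For $\gamma\in\GL_N(H)$, let $P_\gamma$ be the projective $D$-module of pairs $(u_1,u_2)\in S^N\times S^N$ with $\ol u_1=\gamma\ol u_2$. This construction commutes with tensor products and exterior powers. We have $K_0(S)=\mathbb Z$ and $K_1(S)=k^*$. So the Mayer--Vietoris sequence \cite[Theorem 3.3]{Mi71} shows that
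\[
\delta:\ol K_1(H)\to K_0(D),\qquad\delta(\gamma)=[P_\gamma]-N,
\]
is an isomorphism onto the ideal of classes of rank zero. Define $\epsilon:K_0(D)\to\ol K_1(H)$ by $\epsilon(r+\delta(\gamma))=[\gamma]$ for $r\in\mathbb Z$.

\begin{lemma}\label{milnor}
If $\phi:\ol K_1(H)\to V$ has weight $n$, then $\phi\epsilon(\psi_z(y))=L_{n+1}(z)\,\phi\epsilon(y)$ for all $y\in K_0(D)$.
\end{lemma}

\begin{proof}
Let $\gamma$ and $\gamma'$ have sizes $N$ and $N'$. Then $[\gamma\otimes\gamma']=N'[\gamma]+N[\gamma']$ in $K_1(H)$. Comparing with $[P_{\gamma\otimes\gamma'}]=[P_\gamma][P_{\gamma'}]$ gives $\delta(\gamma)\delta(\gamma')=0$. So the image of $\delta$ has square zero.

Both sides of the asserted formula are additive in $y$ and vanish for $y=1$. So let $y=\delta(\gamma)$. Then $\lambda_z(y)=1+\eta$, where $\eta=(1+z)^{-N}\sum_l\delta(\Lambda^l\gamma)z^l$. Hence $\psi_z(y)=z\eta'/(1+\eta)=z\eta'$. By hypothesis $\phi\epsilon(\eta)=L_n(z)\phi(\gamma)$, and the formula follows.
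\end{proof}

\noindent\textbf{Patching on the projective line.}
We have $K_0(\mathbb P^1_B)=K_0(B)\oplus K_0(B)h$, where $h=[\CO(1)]-1$ and $h^2=0$ \cite[\S8]{Q73}. Let $\sigma\in\GL_N(B\otimes_kk(t))$. Choose $q\in k[t]$ with $q(0)\ne0$ such that $\sigma\in\GL_N(B[t]_{tq})$. Patch the trivial bundles on $\Spec(B[t]_q)$ and $\Spec(B[t^{-1}])$ by the rule $u_1=\sigma u_2$. The resulting bundle $E_\sigma$ on $\mathbb P^1_B$ does not depend on $q$ and is trivial along $t=\infty$. Therefore
\[
[E_\sigma]=N+\partial(\sigma)h\quad\text{for a unique }\partial(\sigma)\in K_0(B).
\]

\begin{lemma}\label{line}
The map $\partial$ induces a homomorphism $K_1(B\otimes_kk(t))\to K_0(B)$ which sends $k(t)^*$ into $\mathbb Z$. Moreover,
\[
\sum_l\partial(\Lambda^l\sigma)z^l=(1+z)^N\psi_z(\partial(\sigma)).
\]
\end{lemma}

\begin{proof}
If $\sigma$ has entries in $B[t]_q$, there is an exact sequence $0\to\CO^N\to E_\sigma\to\coker(\sigma)\to0$. For two such matrices we also have $0\to\coker(\sigma')\to\coker(\sigma\sigma')\to\coker(\sigma)\to0$. So $\partial$ is additive on these matrices. Since $E_{t\sigma}=E_\sigma(1)$, we have $\partial(t\sigma)=\partial(\sigma)+N$, and additivity follows in general. Clearly $\partial$ is compatible with stabilization, and on $k(t)^*$ it is the order of vanishing at $t=0$.

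For a projective $B$-module $Q$ we have $\lambda_z(Q(1))=\sum_l[\Lambda^lQ](1+lh)z^l$. Dividing by $\lambda_z(Q)$ gives $\lambda_z(yh)=1+h\psi_z(y)$ for $y=[Q]$, and hence for all $y\in K_0(B)$. Thus $\lambda_z(E_\sigma)=(1+z)^N(1+h\psi_z(\partial(\sigma)))$. As $\Lambda^lE_\sigma=E_{\Lambda^l\sigma}$, it remains to compare the coefficients of $h$.
\end{proof}

Both constructions turn torsion into an Euler characteristic. Let $C$ be a bounded complex of based free modules on the first piece which is acyclic on the overlap. Add a trivial complex to $C$, and choose $(\sigma_l):C'\to C$ over the overlap as in the definition of torsion. Use $(\sigma_l)$ to patch $C$ with the trivial complex $C'$ on the second piece. We obtain a complex of vector bundles which is acyclic at all points of the second piece and agrees with $C$ elsewhere. So it has the same homology as $C$, and
\begin{equation}\label{euler}
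\text{its class in $K_0$ is }\ \delta(\tor(C)),\ \text{ respectively }\ \partial(\tor(C))\,h .
\end{equation}
Here the torsion is computed on the overlap, modulo $k^*$.

\subsection{The inductive step}
We keep the notation above.

\begin{proposition}\label{step}
Let $a\in k^{j+1}$ satisfy $f(a)\ne0$, and let $\phi:\ol K_1(H)\to V$ have weight $j+1$. Put $\omega=\phi(\kappa(x-a))$ and
\[
b=t-f(a),\qquad a'=(b^{w_0}a_0,\dots,b^{w_j}a_j,\,b)\in k(t)^{j+2},
\]
so that $f_{j+1}(a')=b^{N_j}t\ne0$.
\begin{enumerate}
\item There is $\phi':\ol K_1(H_{j+1}(k(t)))\to V$ of weight $j+2$ with $\phi'(\kappa(x-a'))=\omega$.
\item If $j!\,\omega\ne0$, then some projective $B$-module of rank $j+1$ has no unimodular element.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed $S$ diagonally in $D$ and put $c=(-f,0)\in D$. Then $c^2=-fc$ and $D_c=S_f$. Since $c^{N_j}f+c^{N_j+1}=0$, there is a $k$-algebra homomorphism
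\[
\rho:B\to D,\qquad x_i\mapsto c^{w_i}x_i\ \ (i\le j),\qquad x_{j+1}\mapsto c .
\]
On inverting $x_{j+1}$ it becomes the isomorphism \eqref{chart}. Define
\[
\phi'=\phi\circ\epsilon\circ\rho_*\circ\partial .
\]
This map kills $k(t)^*$. By Lemmas \ref{line} and \ref{milnor}, for $\sigma$ of size $N$ we have
\[
\sum_l\phi'(\Lambda^l\sigma)z^l=(1+z)^N\phi\epsilon\bigl(\psi_z(\rho_*\partial(\sigma))\bigr)=(1+z)^NL_{j+2}(z)\,\phi'(\sigma).
\]
So $\phi'$ has weight $j+2$.

Let $\xi$ be the $k$-point of $\Spec(B)$ obtained from $a'$ by setting $t=0$. Under \eqref{chart} it corresponds to the point $a$ of $\Spec(S_f)$. In particular $\xi$ is a regular point, so its residue field has a finite projective resolution and a class $[\xi]\in K_0(B)$. The resolution is locally split exact away from $\xi$, and $\rho$ is an isomorphism over a neighbourhood of $\xi$. Hence $\rho_*[\xi]$ is the class of the residue field of $a\in\Spec(D_c)$. The Koszul complex of $x-a$ over $S$ resolves this residue field and is acyclic over $H$. So \eqref{euler} gives
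\begin{equation}\label{one}
\rho_*[\xi]=\delta(\kappa(x-a)).
\end{equation}

Next, $B[t]_b/\langle x-a'\rangle=k[t]_b/\langle b^{N_j}t\rangle=k$. Thus the $j+2$ entries of $x-a'$ generate the maximal ideal of the point $(\xi,0)$, where $B[t]$ is regular of dimension $j+2$. Their Koszul complex over $B[t]_b$ therefore resolves the residue field of $(\xi,0)$. The class of this point in $K_0(\mathbb P^1_B)$ is $[\xi](1-[\CO(-1)])=[\xi]h$. By \eqref{euler}, the map $\partial$ sends the torsion of this Koszul complex to $[\xi]$. Together with \eqref{one}, this proves (1).

For (2), use Serre's theorem to write $[\xi]=[P]-(j+1)$ with $P$ of rank $j+1$. Projective $S$-modules are free by the Quillen--Suslin theorem, so $P\otimes_BD\cong P_\gamma$ for some $\gamma\in\GL_{j+1}(H)$. By \eqref{one}, $\phi(\gamma)=\omega$. If $P$ has a unimodular element, then $\sum_l(-1)^l[\Lambda^lP]=0$. Applying $\phi\epsilon\rho_*$ and Lemma \ref{fact}, we get $j!\,\omega=0$.
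\end{proof}

\begin{proof}[Proof of Theorem \ref{ex}]
Let $k_0=F(\alpha)$ with $\alpha$ an indeterminate, and let
\[
V=H_0(k_0)^*/k_0^*\cong1+x_0H_0(k_0),\qquad\text{where }H_0(k_0)=k_0[x_0]/\langle x_0^{s_0}\rangle .
\]
The determinant has weight one and sends $\kappa(x_0-\alpha)$ to $\omega=1-x_0/\alpha$.

Now apply Proposition \ref{step}(1) repeatedly. If the coordinates of $a$ are algebraically independent generators of $k$ over $F$, then the coordinates of $a'$ are algebraically independent generators of $k(t)$. So for every $j$ we obtain a homomorphism $\ol K_1(H_j(F(a_0,\dots,a_j)))\to V$ of weight $j+1$ which sends $\kappa(x-a)$ to $\omega$.

(1) If $x-a$ is completable over $H_d(K)$, then $\omega$ is a $d!$-th power in $V$ by Lemma \ref{fact}. Since $d!=0$ in $F$, every such power is congruent to $1$ modulo $x_0^2$. This is not true of $\omega$.

(2) Replace $F$ by $F(a_d)$ and take $j=d-1$, so that the field reached is $K$. The polynomial $(1-x_0/\alpha)^{(d-1)!}$ is non-constant of degree less than $s_0$, so it is non-trivial in $V$. Now apply Proposition \ref{step}(2).
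\end{proof}

\section{Applications}\label{app}

We now deduce the remaining results stated in the introduction.

\subsection{The question of Lindel}

\begin{proof}[Proof of Theorem \ref{B}]
The condition is clearly necessary. For the converse, let $\m_1,\dots,\m_r$ be the maximal ideals of $R_0$ which lie in some top prime. Put $\fa=\bigcap\m_i$ and $\fc=R_+\cap\fa R$. Then $\fc$ lies in every degenerate prime, and $R/\fc$ is the fibre product of $R_0$ and $\prod R/\m_iR$ over $\prod R_0/\m_i$.

Fix $p_0\in\Um(P/R_+P)$ and write $P/\m_iP=R/\m_iR\oplus Q_i$. As $d\ge2$, the elementary group of this module acts transitively on the non-zero vectors of its reduction modulo $R_+$. So $P/\m_iP$ has a unimodular element which agrees with $p_0$ over $R_0/\m_i$. These elements patch to a unimodular element of $P/\fc P$. Hence there is a surjection $P\sur R/\fc$, and it lifts to a surjection $P\sur R$ by Theorem \ref{lift}.

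Finally, assume (L1) and (L3). Then $P/R_+P$ has a unimodular element by Serre's theorem. If $\m\supset J(R_0,P)$, then $P/\m P$ has one by (L3). Otherwise $P/\m P$ is extended from the field $R_0/\m$, and so it is free.
\end{proof}

\subsection{Generating modules efficiently}

\begin{theorem}\label{gen}
Let $R$ be non-degenerate and $\dim(A)=d$. Then every $A$-module $M\ne0$ is generated by
\[
n=\max\{\mu(M_\p)+\dim(A/\p):\ \p\in\Supp(M),\ \dim(A/\p)<d\}
\]
elements.
\end{theorem}

\begin{proof}
We may assume that $R$ is reduced. If $\dim\Supp(M)<d$, the assertion is Forster's theorem (see \cite{EE}). Otherwise $n\ge d$. Let $A^N\sur M$ be a surjection with $N>n$ and kernel $Q$. It suffices to find $x\in Q$ which is unimodular in $A^N$. Indeed, $A^N/Ax$ is then stably free of rank $N-1\ge d$, hence free by Theorem \ref{can} or Bass's theorem, and we can repeat the argument.

Let $w(\p)=N-\mu(M_\p)$, the rank of $Q\otimes k(\p)\to k(\p)^N$. If $\dim(A/\p)<d$, then $w(\p)>\dim(A/\p)$. If $\dim(A/\p)=d$, then $w(\p)\ge d$ by semicontinuity. So the closed set $\{w<d\}$ has the form $V(\fb)$ with $\dim(A/\fb)\le d-2$.

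Let $\CT$ consist of the contractions to $R$ of the primes with $\dim(A/\p)=w(\p)=d$. By Lemma \ref{hom}(1), the submodule $\Omega^{-1}Q$ of a free module is free of rank $d$. Choose $g\in\Omega\cap R_+$ with $Q_g\cong A_g^d$.

On $V(g\fb)$ we have $w(\p)>\dim(A/\p)$. Under this condition \cite[Theorem A]{EE} provides $x\in Q$ which is unimodular in $(A/g\fb)^N$. By Proposition \ref{remove} we may assume that $x$, as an element of $Q$, has no zeros outside $V(g\fb)$. At those primes $Q\otimes k(\p)\to k(\p)^N$ is injective. Thus $x$ is unimodular in $A^N$.
\end{proof}

\subsection{Monoid rings}

\begin{corollary}\label{monoid}
Let $B$ be a ring of finite dimension at least one, and let $M$ be a finitely generated commutative cancellative monoid of rank $r\ge1$. Then the conclusions of Theorem \ref{A} hold for $A=B[M]$ and $d=\dim(B[M])$.
\end{corollary}

\begin{proof}
We have $d=\dim(B)+r$ by \cite[Theorem 4.23]{BG}. If $M$ is a group, write $M=\mathbb Z\times M'$; then $B[M]$ is a localization of $B[\mathbb N\times M']$. So it suffices to find a non-degenerate grading on $B[M]$ when $M$ is not a group.

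In that case the cone spanned by $M$ is not a linear space, so there is a non-zero homomorphism $\ell:M\to\mathbb N$. Grade $B[M]$ by $\ell$. The degree zero part $B[\ell^{-1}(0)]$ has dimension less than $d$. Each closed fibre is a quotient of $k(\p)[M]$ for some $\p\in\Spec(B)$, so it has dimension at most $r<d$.
\end{proof}

\subsection{Optimality of the rank}

\begin{theorem}\label{opt}
Let $1\le m\le d-1$. In every characteristic there is an affine graded domain $R$ with $\dim(R)=d$ and $\dim(R_0)=m$ over which some projective module of rank $d-1$ has no unimodular element. If the characteristic is a prime $p\le d-1$, then $R$ can be chosen to have, in addition, a non-free stably free module of rank $d-1$.
\end{theorem}

\begin{proof}
By Theorem \ref{ex}, such modules exist over $C=H_{d-1}(K)$ if $s_0>(d-2)!$. The elements $y_i=x_i^{s_i}\in C$, for $1\le i\le m$, are algebraically independent over $K$ and have the same degree $N_{d-1}$. Let
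\[
R=C[y_1X,\dots,y_mX]\subset C[X],\qquad\deg X=-N_{d-1}.
\]
This is an $\mathbb N$-graded affine domain of dimension $d$, and $R_0=K[y_1X,\dots,y_mX]$ has dimension $m$. Setting $X=0$ retracts $R$ onto $C$, so the modules keep their properties after extension to $R$.
\end{proof}

\subsection{The Hermite ring conjecture}

\begin{proof}[Proof of Theorem \ref{D}]
Let $p\le d$, $F=\mathbb F_p$, $s_0=2$ and $H=H_d(K)$. Let $Q$ be the stably free $H[T]$-module defined by the unimodular row $(x_iT^{N_d/s_i}-a_i)_{0\le i\le d}$. It is free at $T=0$. By Theorem \ref{ex} it is not free at $T=1$. So $Q$ is not extended from $H$. By Quillen's patching theorem \cite[Theorem 1]{Q76}, the $H_{\mathfrak n}[T]$-module $Q_{\mathfrak n}$ is not free for some maximal ideal $\mathfrak n\subset H$.

The $s_i$ are pairwise coprime, so $p$ divides at most one of them. By the Jacobian criterion, $H$ is smooth over $K$ away from the origin. Lindel \cite{Li81} proved that projective $B[T]$-modules are free when $B$ is a regular local ring essentially of finite type over a field. Hence $\mathfrak n=H_+$, and $B=H_{\mathfrak n}$ is the required ring. The case $p=d=2$ gives the row displayed in the theorem.
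\end{proof}

\end{document}
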